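\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Zero Lyapunov exponents and short loops]{Zero Lyapunov exponents and short loops\\ on square-tiled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37D25, 37D40; Secondary: 14D07, 30F60}
\keywords{Kontsevich--Zorich cocycle, square-tiled surfaces, towers of covers}

\begin{document}

\begin{abstract}
On a square-tiled cyclic cover, two thirds of the Kontsevich--Zorich exponents can vanish. We prove that degeneracy on this scale always has a local cause: if a square-tiled surface with $n$ squares has more than $\varepsilon n$ zero exponents, then more than $n/R$ of its squares lie on essential loops crossing at most $R$ squares, where $R$ depends only on $\varepsilon$. The same holds for the covers of any fixed flat surface. In particular, along every residual tower of covers the proportion of zero exponents tends to zero, and we show that the convergence can be arbitrarily slow. No symmetry or genericity is assumed. The proof rests on a Torelli-type phenomenon for infinite covers: a single common holomorphic class forces two complex structures to coincide.
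\end{abstract}

\maketitle

\section{Introduction}

The Kontsevich--Zorich cocycle describes how the cohomology of a flat surface is distorted along the Teichm\"uller flow. In genus $g$ it has $g$ nonnegative Lyapunov exponents, which govern the deviation of ergodic averages of translation flows. G.~Forni \cite{Forni} proved that none of them vanishes for the canonical measures on strata of Abelian differentials. For other $\mathrm{SL}(2,\mathbb R)$-invariant measures zero exponents do occur, and one would like to know how many there can be and what produces them.

The basic examples are the square-tiled cyclic covers studied by G.~Forni, C.~Matheus and A.~Zorich \cite{FMZ}. Two of them, in genera three and four, have only one positive exponent. By the work of M.~M\"oller \cite{Moeller}, D.~Aulicino \cite{Aulicino}, and D.~Aulicino and C.~Norton \cite{AN}, no other invariant measure on Abelian differentials of genus $g\ge2$ has this property. Cyclic covers remain very degenerate in large genus, where about $2g/3$ of their exponents can vanish. In the other direction, the formula of A.~Eskin, M.~Kontsevich and A.~Zorich \cite{EKZ} for the sum of the exponents shows that, for holomorphic differentials, at most $(5g+1)/6$ of them vanish.

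Confirming a conjecture from \cite{FMZzero}, S.~Filip \cite{FilipZero} proved that the number of zero exponents is determined by the Zariski closure of the monodromy group. This leaves open the question of which surfaces have a degenerate monodromy group. Even for a regular cover the group is unknown in general, because it may be smaller than the deck transformations predict.

In this paper we prove a converse to the cyclic construction. A cyclic cover is full of short essential loops, since its deck group satisfies short relations. We show that such loops are present \emph{whenever} the spectrum degenerates on a macroscopic scale. For every $\varepsilon>0$ there is $R$ such that a square-tiled surface with $n$ squares has at most $\varepsilon n$ zero exponents, unless more than $n/R$ of its squares lie on essential loops of combinatorial length at most $R$. The statement holds for the covers of an arbitrary flat surface, arithmetic or not (Theorem~\ref{th:main}). It implies that along every residual tower all but $o(g)$ of the exponents are positive. It also has a counterpart for arbitrary algebraic families of curves: in such a tower, Xiao's bound $(5g+1)/6$ for the dimension of the fixed part of the Jacobians \cite{Xiao} improves to $o(g)$.

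The proof compares two points of one Teichm\"uller geodesic. By Filip's theorem, zero exponents give cohomology classes which are holomorphic at both points. If there are many such classes and few short loops, some of the classes survive on a simply connected limit surface. There they become holomorphic \emph{functions}, for two complex structures, with the same boundary values. A holomorphic curve is determined by its boundary, so we get a holomorphic correspondence between the two structures. We show that it consists of isomorphisms, and this contradicts the extremality of Teichm\"uller maps.

The argument is by compactness. It does not give an effective value of $R$, and it does not bound the positive exponents from below.

\smallskip
\noindent\textbf{Additional bibliographic remarks.}
The closest earlier work known to us is that of C.~McMullen \cite{McMullen}, who studied the Siegel distance between the Jacobians of covers of two Riemann surfaces. That distance measures the largest distortion in cohomology, whereas we count the undistorted directions. Classes in the homology of covers with finite orbit under the whole mapping class group are the subject of a conjecture of A.~Putman and B.~Wieland \cite{PW}. The passage to an infinite cover follows W.~L\"uck \cite{Lueck} and I.~Benjamini and O.~Schramm \cite{BS}. We also use several classical ideas: that a boundary determines a holomorphic curve (J.~Wermer \cite{Wermer}, here in the form given by H.~Alexander \cite{Alexander}), L.~Garnett's Liouville theorem for foliations \cite{Garnett}, the constant valence of M.~Heins's maps of type Bl \cite{Heins}, P.~J.~Myrberg's use of the Blaschke condition on a branched cover of the disc, and the length--area method of Gr\"otzsch and Teichm\"uller.

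\subsection{Reader's guide}
Covers and short loops are defined in Section~\ref{ss:covers}. This is enough to read the main results, which are stated in Section~\ref{ss:main}. Sections~\ref{ss:limits} and~\ref{ss:natural} introduce limits of covers. Section~\ref{s:two} contains the core of the paper, a comparison of two Hodge structures which involves no Lyapunov exponents. In Section~\ref{ss:monodromy} we recall the results which link it to the cocycle. Appendix~\ref{a:rate} uses cyclic covers to show that there is no rate of convergence.

\section{Tiled covers and their limits}

\subsection{Covers of a flat surface}\label{ss:covers}

A \emph{flat surface} $S=(X,q)$ is a compact connected Riemann surface with a nonzero quadratic differential having at most simple poles. We allow $q$ to be the square of a holomorphic $1$-form.

Throughout the paper we fix a flat surface $S_0=(X_0,q_0)$ and a nonempty finite set $\Sigma\subset X_0$ containing the zeroes and poles of $q_0$. We put $X_0^*=X_0\setminus\Sigma$. We also fix an embedded graph with vertex set $\Sigma$ and smooth edges whose complement is an open disc $P$, and a point $o\in P$.

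By a \emph{cover} of $S_0$ we mean a flat surface $S=(X,q)$ with a branched covering $X\to X_0$, unramified over $X_0^*$, such that $q$ is the pullback of $q_0$ and \emph{has no poles}. A cover of degree $n$ is tiled by $n$ copies of $P$. Its \emph{dual graph} is drawn in $X$: the vertices are the preimages of $o$, and one edge crosses each side of the tiling.

\begin{definition}
We denote by $n_R(S)$ the number of vertices of the dual graph which lie on a closed path of length at most $R$ that is not null-homotopic in the closed surface $X$.
\end{definition}

\begin{example}
Let $S_0$ be the square torus, $\Sigma$ the origin and $P$ the unit square. The covers are the square-tiled translation surfaces, and $n_R(S)$ counts the squares lying on an essential closed chain of at most $R$ squares. A chain which turns around a conical point is not essential.
\end{example}

\subsection{Limits of covers}\label{ss:limits}

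Fix an integer $\ell\ge1$. Let $\mathcal G$ be the set of isomorphism classes of connected unramified coverings $Y^*\to X_0^*$, finite or infinite, endowed with a root vertex and with a set $T$ of vertices such that every vertex is at distance at most $2\ell$ from $T$ in the dual graph. Two elements are close if they agree on a large ball of the dual graph around the root. The space $\mathcal G$ is compact and metrizable, and $\Pi=\pi_1(X_0^*,o)$ acts on it by moving the root.

We write $Y$ for the surface obtained from $Y^*$ by filling in the punctures with finite ramification index. We often use the same letter for the element of $\mathcal G$.

A finite cover with a set $T$ and a uniformly random root defines a $\Pi$-invariant probability measure on $\mathcal G$.

\begin{lemma}\label{lm:simply}
Let $S_j$ be covers of degrees $n_j$ with $n_{R_j}(S_j)\le n_j/R_j$, where $R_j\to\infty$. Let $\nu$ be a weak limit of the associated measures, for any choice of the sets $T$. Then $\nu$-almost every $Y$ is simply connected and noncompact, and the pullback of $q_0$ to $Y$ has no poles.
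\end{lemma}

\begin{proof}
Let $Y$ belong to the support of $\nu$. Along a subsequence, $Y$ is a limit of the $S_j$, rooted at vertices which lie on no essential closed path of length at most $R_j$. A pole of $Y$ would be visible in a finite ball, so there is none.

Let $c$ be a smooth simple closed curve in $Y^*$. For large $j$ it has a copy in $S_j$. This copy is null-homotopic, so it bounds a disc $\Delta_j$. Since $\log|q|$ is subharmonic, the isoperimetric inequality of \cite{BR} gives
$$
\operatorname{area}(\Delta_j)\le \operatorname{length}(c)^2/4\pi .
$$
A tile which meets $\Delta_j$ either meets $c$ or is contained in $\Delta_j$. Hence the number of these tiles is bounded. They form a connected subset of the dual graph, so they lie in a ball of bounded radius around the root. For large $j$ the disc $\Delta_j$, together with the ramification points inside it, therefore has a copy in $Y$.

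Thus every simple closed curve in $Y$ bounds a disc, and $Y$ is simply connected. It is not a sphere, since it carries a nonzero holomorphic quadratic differential.
\end{proof}

\subsection{Natural functions}\label{ss:natural}

We call a function or a subset attached to $Y\in\mathcal G$ \emph{natural} if it is compatible with isomorphisms, is independent of the root, and depends measurably on $Y$. All natural objects below are obtained from semicontinuous functions by countable operations, so their measurability presents no difficulty.

A limit $\nu$ as above is $\Pi$-invariant. It also satisfies the \emph{mass transport principle} \cite{BS,AL}: for every natural function $M\ge0$ of two vertices,
\begin{equation}\label{eq:mtp}
\int\sum_{y}M(\mathrm{root},y)\,d\nu=\int\sum_{y}M(y,\mathrm{root})\,d\nu .
\end{equation}
Both properties persist when $\nu$ is conditioned on a $\Pi$-invariant event.

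\begin{lemma}\label{lm:liouville}
Let $\nu$ be a $\Pi$-invariant probability measure on $\mathcal G$. Endow all the surfaces $Y$ with the pullback of one complex structure on $X_0$. A natural continuous superharmonic function $f\colon Y\to[0,1]$ is constant on $\nu$-almost every $Y$.
\end{lemma}

\begin{proof}
The root identifies $Y^*$ with a quotient of the universal cover of $X_0^*$. Lift $f$ to the universal cover and average over $\nu$. By invariance, the average descends to a bounded superharmonic function on $X_0^*$. Such a function on a punctured compact surface is constant.

It follows that, for each coordinate disc, the mean value inequality for $f$ is almost surely an equality. Using countably many discs and continuity, we see that $f$ is almost surely harmonic on $Y^*$. The same argument applies to the superharmonic function $2f-f^2$. So both $f$ and $f^2$ are harmonic, and $df=0$.
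\end{proof}

\section{Two complex structures on a cover}\label{s:two}

\subsection{Common holomorphic classes}\label{ss:common}

Fix $t>0$. Let $z=x+iy$ be a flat coordinate, so that $q=dz^2$. Every cover carries its complex structure $J$, and a second complex structure $J'$ defined by the coordinates
$$
z'=e^{t}x+ie^{-t}y .
$$
The identity map is quasiconformal from $J$ to $J'$, and the two coordinates define the same area element. Let $F(S)$ and $F'(S)$ be the subspaces of $H^1(X,\mathbb C)$ formed by the classes of $J$-holomorphic and of $J'$-holomorphic $1$-forms.

\begin{theorem}\label{th:hodge}
For every $\varepsilon>0$ there exists $R$ such that every cover $S$ of $S_0$ of degree $n$ with $n_R(S)\le n/R$ satisfies
$$
\dim_{\mathbb C}\big(F(S)\cap F'(S)\big)\le\varepsilon n .
$$
\end{theorem}

The proof occupies the rest of Section~\ref{s:two}. Suppose that the statement fails for some $\varepsilon$. Then there are covers $S_j$ as in Lemma~\ref{lm:simply} with $\dim (F(S_j)\cap F'(S_j))>\varepsilon n_j$.

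Take $\ell\ge2/\varepsilon$. Let $T_j$ be a maximal set of vertices of $S_j$ with pairwise distances greater than $2\ell$. Every vertex is within $2\ell$ of $T_j$. The balls of radius $\ell$ around the points of $T_j$ are disjoint, so $|T_j|\le\max(1,n_j/\ell)$. After passing to a subsequence, the associated measures $\nu_j$ on $\mathcal G$ converge to a measure $\nu$.

For $Y\in\mathcal G$, let $\mathcal V(Y)$ be the space of triples $(\alpha,\beta,G)$ on $Y^*$ such that $\alpha$ is a square integrable $J$-holomorphic $1$-form, $\beta$ is a square integrable $J'$-holomorphic $1$-form, and $G$ is a function with
\begin{equation}\label{eq:triple}
dG=\alpha-\beta,\qquad G|_T=0 .
\end{equation}
This is a Hilbert space for the squared norm $\|\alpha\|^2+\|\beta\|^2$, where $\|\alpha\|^2=\frac i2\int\alpha\wedge\bar\alpha$. The forms extend holomorphically to $Y$, and $G$ extends continuously. Writing $|\alpha|=|\alpha/dz|$, put
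$$
b_Y(x)=\sup_{\|\alpha\|^2+\|\beta\|^2\le1}|\alpha(x)|^2=\sum_i|\alpha_i(x)|^2 ,
$$
where $(\alpha_i,\beta_i,G_i)$ is an orthonormal basis of $\mathcal V(Y)$. By the mean value inequality, $b_Y$ is bounded over each compact subset of $X_0^*$, uniformly in $Y$. By Montel's theorem, it is upper semicontinuous in $Y$.

\begin{lemma}\label{lm:survive}
With positive $\nu$-probability, $b_Y$ is not identically zero.
\end{lemma}

\begin{proof}
On the closed surface $S_j$, each class in $F\cap F'$ gives a pair $(\alpha,\beta)$ and a function $G$ determined up to a constant. Hence
$$
\dim\mathcal V(S_j)\ge\varepsilon n_j+1-|T_j|\ge\varepsilon n_j/2 .
$$
Cohomologous forms $\alpha$ and $\beta$ have the same norm, so the integral of $b_{S_j}$ over $S_j$ is at least $\varepsilon n_j/4$.

We check that this mass does not concentrate over $\Sigma$. Choose disjoint $J$-coordinate discs $\{|\xi|<1\}$, avoiding $o$, around the points of $\Sigma$. Let $K$ be the complement in $X_0$ of the discs $\{|\xi|<\delta\}$. A component of the preimage of $\{|\xi|<1\}$ is a disc with a coordinate $w$ such that $w^e=\xi$. On it, $b_{S_j}$ is at most the Bergman density of the disc, for which the forms $w^{k-1}dw$ are an orthogonal basis. So its integral over $\{|\xi|<\delta\}$ is at most
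$$
\sum_{k\ge1}\delta^{2k/e}\le\frac{e}{2\log(1/\delta)} .
$$
The indices $e$ add up to $|\Sigma|\,n_j$. For a small $\delta$ independent of $j$, the integral of $b_{S_j}$ over the preimage of $K$ is therefore at least $\varepsilon n_j/8$.

Let $I(Y)$ be the integral of $b_Y$ over the part of the root tile lying above $K$. We have shown that $\int I\,d\nu_j\ge\varepsilon/8$. As $I$ is bounded and upper semicontinuous, $\int I\,d\nu\ge\varepsilon/8$.
\end{proof}

From now on we condition $\nu$ on the invariant event $b_Y\not\equiv0$, and $Y$ denotes a typical surface. By Lemma~\ref{lm:simply} it is simply connected, and it carries a nonzero square integrable holomorphic form. Thus $(Y,J)$ is isomorphic to the unit disc $\mathbb D$. So is $(Y,J')$, which is quasiconformally equivalent to it.

Each element of $\mathcal V(Y)$ can now be written as
$$
(du,\ dv,\ u-v),
$$
where $u$ is a $J$-holomorphic function and $v$ is a $J'$-holomorphic function. The pair $(u,v)$ is unique up to adding the same constant to both. We fix pairs $(u_i,v_i)$ representing an orthonormal basis, with $u_1$ nonconstant.

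\subsection{Boundary values}

The set $T$ was introduced for the sake of the next lemma, which says that $u$ and $v$ agree at infinity. Identify $(Y,J)$ with $\mathbb D$. Let $W_0$ be the Sobolev space $W^{1,2}_0(\mathbb D)$, that is, the completion of the test functions in the Dirichlet norm.

\begin{lemma}\label{lm:boundary}
For every element of $\mathcal V(Y)$, the function $G=u-v$ belongs to $W_0$.
\end{lemma}

\begin{proof}
The function $G$ is continuous, and by quasiconformality its Dirichlet integral for $J$ is finite. Let $\tilde K\subset Y$ be the preimage of $K$. Since $\alpha$ and $\beta$ are square integrable, the mean value inequality shows that they tend to zero at infinity in $\tilde K$. Every point of $\tilde K$ is joined to $T$ by a path in $\tilde K$ of bounded length. By \eqref{eq:triple}, $G$ also tends to zero at infinity in $\tilde K$.

Let $f$ be the real or the imaginary part of $G$. For $\eta>0$ put
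$$
f_\eta=\operatorname{sign}(f)\max(|f|-\eta,0).
$$
As $\eta\to0$, these functions converge to $f$ uniformly and in the Dirichlet norm. So it suffices to show that $f_\eta\in W_0$.

The restriction of $f_\eta$ to $\tilde K$ has compact support. Let $\chi$ be a test function equal to one near this support. Then $\chi f_\eta\in W_0$, and $(1-\chi)f_\eta$ vanishes on $\tilde K$. The latter function is the sum, orthogonal for the Dirichlet norm, of its restrictions to the components of $Y\setminus\tilde K$.

Each component is either a relatively compact disc or a half-plane with coordinate $\log\xi$. In both cases the restriction has finite Dirichlet integral and vanishes on the boundary. It is therefore a limit of test functions supported in the component. (For a half-plane, map it conformally to a disc: the trace vanishes outside one point.) Hence $(1-\chi)f_\eta\in W_0$.
\end{proof}

\subsection{A holomorphic correspondence}

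We need the following result, which extends theorems of J.~King and of R.~Harvey and B.~Shiffman.

\begin{theorem}[\cite{Alexander}]\label{th:alexander}
A closed locally rectifiable current of bidimension $(1,1)$ in $\mathbb C^N$ is a holomorphic chain, that is, a locally finite integer combination of currents of integration over closed analytic curves.
\end{theorem}

Consider the analytic set
$$
Z=\{(x,y)\in(Y,J)\times(Y,J')\ :\ u_i(x)=v_i(y)\ \text{ for all } i\}.
$$
Since $u(x)-v(y)$ is a bounded linear functional on $\mathcal V(Y)$, the set $Z$ does not depend on the basis. Thus it is natural, and so is the union $Z_1$ of its one-dimensional components.

\begin{lemma}\label{lm:curve}
The set $Z_1$ is not empty. Each of the two projections is nonconstant on every component of $Z_1$, and has a finite fiber over almost every point of $Y$.
\end{lemma}

\begin{proof}
Put $U=(u_1,\dots,u_N)$ and $V=(v_1,\dots,v_N)$. These maps $Y\to\mathbb C^N$ are holomorphic for $J$ and $J'$ respectively, and have finite area. So
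$$
C=U_*[Y]-V_*[Y]
$$
is a locally rectifiable current of bidimension $(1,1)$ and of finite mass.

Let us show that $C$ is closed. Let $\theta$ be a smooth compactly supported $1$-form on $\mathbb C^N$. By Lemma~\ref{lm:boundary} there are test maps $\phi_k$ converging to $U-V$ in the Dirichlet norm and almost everywhere. By Stokes' theorem,
$$
\int_Y(U-\phi_k)^*d\theta=\int_YU^*d\theta .
$$
The coefficients of $d\theta$ are bounded and continuous, so the left side converges to $\int_YV^*d\theta$. Thus $C(d\theta)=0$.

By Theorem~\ref{th:alexander}, $C$ is a holomorphic chain. A nonempty closed analytic curve in $\mathbb C^N$ has infinite area. Hence $C=0$. Taking $N=1$, we see that $v_1$ is nonconstant.

By the area formula, $u_1^{-1}(w)$ and $v_1^{-1}(w)$ are finite for almost every $w\in\mathbb C$. Testing $C=0$ on multiples of $dw_1\wedge d\bar w_1$ gives
$$
U\big(u_1^{-1}(w)\big)=V\big(v_1^{-1}(w)\big)\qquad\text{for almost every } w .
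$$
So for almost every $x\in Y$ and every $N$, the finite set $v_1^{-1}(u_1(x))$ contains a point $y$ with $U(x)=V(y)$. One of its points works for all $N$. Therefore $Z$ is uncountable, and $Z_1$ is not empty. The other assertions hold because $Z$ lies in the curve $u_1(x)=v_1(y)$.
\end{proof}

A priori, a branch of $Z_1$ could escape to infinity in one factor while staying bounded in the other. We exclude this by means of Brownian motion.

Let $B_s$, $0\le s<\tau$, be Brownian motion on $(Y,J)\simeq\mathbb D$, stopped when it reaches the boundary. Let $Q_s$ be the sum over $i$ of the quadratic variations of $u_i(B)$ up to time $s$. If $\zeta$ is the coordinate on $\mathbb D$, then
$$
Q_s=2\int_0^s\rho(B_r)\,dr,\qquad \rho=\sum_i\Big|\frac{du_i}{d\zeta}\Big|^2 .
$$
The function $\rho$ is smooth and not identically zero. Quadratic variation is unaffected by a change of time, so the law of $Q_\tau$ does not depend on the coordinate.

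\begin{lemma}\label{lm:infinite}
For every starting point, $Q_\tau=\infty$ almost surely. The same holds for the functions $v_i$ and Brownian motion on $(Y,J')$.
\end{lemma}

\begin{proof}
The function $h(x)=\mathbb E_x\,e^{-Q_\tau}$ is natural and takes values in $[0,1]$. By the Feynman--Kac formula it solves $\Delta h=4\rho h$. So $1-h$ is superharmonic, and $h$ is constant by Lemma~\ref{lm:liouville}. As $\rho\not\equiv0$, this constant is zero. The proof for $J'$ is the same, because $v_1$ is nonconstant.
\end{proof}

\begin{lemma}\label{lm:graphs}
The curve $Z_1$ is the union of the graphs of finitely many biholomorphic maps $(Y,J)\to(Y,J')$.
\end{lemma}

\begin{proof}
Let $\hat Z$ be the normalization of $Z_1$, and let $p$ and $p'$ be its projections. The map $(p,p')\colon\hat Z\to Y\times Y$ is proper, and $u_i\circ p=v_i\circ p'$ for all $i$.

\emph{Brownian paths lift.} Start $B$ at a point $x$ which is not a critical value of $p$, and choose a preimage of $x$. Almost surely $B$ avoids the countable set of critical values. Let $\hat B$ be its lift, defined on a maximal interval $[0,\sigma)$ with $\sigma\le\tau$.

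Suppose that $\sigma<\tau$. As $s\to\sigma$, the path $\hat B_s$ has no limit point in $\hat Z$, since otherwise the lift would continue. But $B_s$ converges in $Y$, so $p'(\hat B_s)$ leaves every compact subset of $Y$. By conformal invariance, $p'(\hat B)$ is a time change of a Brownian motion on $(Y,J')$, which on this event has run for its whole lifetime. By Lemma~\ref{lm:infinite}, the sum of the quadratic variations of the processes $v_i(p'(\hat B))=u_i(B)$ on $[0,\sigma)$ is then infinite. This contradicts $Q_\sigma<\infty$. Hence $\sigma=\tau$ almost surely.

\emph{The number of sheets is constant.} Let $O_k$ be the open set of points having at least $k$ preimages under $p$, counted with multiplicity. If $O_k$ is not empty, start $B$ at a point of $O_k$ which is not a critical value. Its $k$ lifts remain distinct, so $B$ almost surely stays in $O_k$. The closed set $Y\setminus O_k$ is therefore polar, and in particular has measure zero. By Lemma~\ref{lm:curve}, there is a largest $m\ge1$ for which $O_m$ is not empty.

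Identify $(Y,J')$ with $\mathbb D$. For $x\in O_m$ put
$$
A(x,y)=\prod_{\omega\in p^{-1}(x)}\big(y-p'(\omega)\big),
$$
the product being taken with multiplicities. The coefficients of this polynomial are bounded holomorphic functions on $O_m$. They extend holomorphically across the polar set $Y\setminus O_m$. The largest modulus of a root is a subharmonic function of $x$, so all roots lie in the open disc for every $x\in Y$. The curves $Z_1$ and $\{A=0\}$ agree over $O_m$, and each is the closure of its part over $O_m$. So they are equal.

\emph{The sheets do not meet.} The discriminant of $A$ is a bounded holomorphic function on $(Y,J)\simeq\mathbb D$. It is not identically zero, because $\hat Z\to Z_1$ is injective outside a countable set. Its zero set $E$ consists of the points over which $Z_1$ has fewer than $m$ points, so $E$ is natural.

Let $g_Y$ be the Green function of $(Y,J)$. Since $E$ satisfies the Blaschke condition, the sum $\sum_{a\in E}g_Y(\cdot,a)$ converges to a Green potential, whose infimum is zero. The function
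$$
f=\min\Big(1,\ \sum_{a\in E}g_Y(\cdot,a)\Big)
$$
is natural, continuous and superharmonic, and it equals one on $E$. By Lemma~\ref{lm:liouville}, $E$ is empty.

As $Y$ is simply connected, the roots of $A$ are $m$ single-valued holomorphic functions. So the components of $Z_1$ are graphs over the first factor. Exchanging the roles of $J$ and $J'$, we see that they are also graphs over the second factor.
\end{proof}

\subsection{The length--area argument}

\begin{proof}[End of the proof of Theorem~\ref{th:hodge}]
Let $\psi_1,\dots,\psi_m\colon(Y,J')\to(Y,J)$ be the inverses of the maps in Lemma~\ref{lm:graphs}. They form a natural finite set. We regard them as homeomorphisms of $Y$, and measure lengths and areas in the flat metric $|q|$.

In flat coordinates $\psi_k$ is a holomorphic function of $z'$; let $\psi_k'$ be its derivative. Then $\psi_k$ has Jacobian $|\psi_k'|^2$, and it stretches vertical vectors by the factor $e^{-t}|\psi_k'|$. Consider the natural functions
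$$
a=\frac1m\sum_k|\psi_k'|,\qquad
\mathcal J=\frac1m\sum_k|\psi_k'|^2,\qquad
D(x)=\max_k\operatorname{dist}\big(x,\psi_k(x)\big).
$$
Let $\mathbb E$ denote the average over $\nu$ and over a uniformly random point of the root tile.

Denote by $P_y$ the tile of a vertex $y$, and apply \eqref{eq:mtp} to
$$
M(y_1,y_2)=\frac1m\sum_k\operatorname{area}\big(\psi_k(P_{y_1})\cap P_{y_2}\big).
$$
The sum over $y_2$ is the integral of $\mathcal J$ over $P_{y_1}$, and the sum over $y_1$ is the area of $P$. Thus $\mathbb E\,\mathcal J=1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:area}
\mathbb E\,a\le1 .
\end{equation}

Now follow the vertical line from the random point, in one of the two directions chosen at random. This gives a unit speed path $x_s$, which almost surely avoids the points over $\Sigma$. The vertical flow preserves area on $S_0$, and $\nu$ is $\Pi$-invariant. So the law of the pointed surface $(Y,x_s)$ does not depend on $s$.

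On a simply connected surface with a holomorphic quadratic differential, a straight segment is the shortest path between its endpoints \cite[\S16]{Strebel}. Therefore the image under $\psi_k$ of the segment from $x_0$ to $x_L$ has length at least $L-D(x_0)-D(x_L)$. This length is also nonnegative. Averaging over $k$ and taking expectations, we get
$$
e^{-t}\,\mathbb E\,a\ \ge\ 1-2\,\mathbb E\min(1,D/L).
$$
Since $D$ is finite, the right side tends to one as $L\to\infty$. Thus $\mathbb E\,a\ge e^t>1$, which contradicts \eqref{eq:area}.
\end{proof}

\section{Zero Lyapunov exponents}

\subsection{Zero exponents and monodromy}\label{ss:monodromy}

Let $S=(X,q)$ be a flat surface of genus $g$. By \cite{EM,EMM}, the closure of its $\mathrm{SL}(2,\mathbb R)$-orbit is the support of a canonical ergodic invariant probability measure, and every ergodic invariant probability measure arises in this way. Let $\lambda_1\ge\dots\ge\lambda_g\ge0$ be the nonnegative exponents of the bundle with fiber $H^1(X,\mathbb R)$. When $q$ is not a square, these are the exponents $\lambda_i^+$ of \cite{FMZ}. We put
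$$
z(S)=\#\{i:\lambda_i=0\}.
$$

Orbit closures for $\mathrm{GL}^+(2,\mathbb R)$ are quasi-projective varieties \cite{FilipAlg}. So, on a smooth finite cover of the orbit closure, our bundle is a polarized integral variation of Hodge structure over an algebraic base. When $q$ is not a square, it is the invariant part of the Hodge bundle of the orienting double covers. Let $\mathbf M$ be the identity component of the Zariski closure of its monodromy group. We need two known results.

\begin{theorem}[\cite{FilipZero}]\label{th:filip}
The number $2z(S)$ equals the dimension of the subspace of $H^1(X,\mathbb R)$ fixed by a maximal $\mathbb R$-split torus of $\mathbf M$.
\end{theorem}

\begin{theorem}[Deligne; see \cite{Andre} and {\cite[\S3]{Moonen}}]\label{th:deligne}
Consider a polarized integral variation of Hodge structure of weight one over a smooth connected quasi-projective variety. Its connected algebraic monodromy group $\mathbf M$ is semisimple and is normalized by the Weil operator of each fiber. The Hodge structures obtained on one fiber by parallel transport all lie in one orbit of the identity component $\mathbf M(\mathbb R)^+$.
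\end{theorem}

\begin{lemma}\label{lm:zero}
For every flat surface $S$ and every $t>0$,
$$
z(S)\le\dim_{\mathbb C}\big(F(S)\cap F'(S)\big).
$$
\end{lemma}

\begin{proof}
Let $W$ be the Weil operator of $(X,J)$. Conjugation by $W$ is a Cartan involution of the symplectic group. By Theorem~\ref{th:deligne} it restricts to a Cartan involution of $\mathbf M(\mathbb R)^+$, whose fixed group preserves $F$.

The surface $(X,J')$ lies on the orbit of $S$. By Theorem~\ref{th:deligne} and the Cartan decomposition, $F'=\exp(\Xi)F$ for an element $\Xi$ of the Lie algebra of $\mathbf M(\mathbb R)$ which anticommutes with $W$. Such an element is tangent to a maximal split torus. By Theorem~\ref{th:filip}, $\dim_{\mathbb R}\ker\Xi\ge2z(S)$.

The kernel of $\Xi$ is stable under $W$. So its complexification meets $F$ in a subspace of dimension at least $z(S)$. This subspace is fixed by $\exp(\Xi)$, and hence lies in $F'$.
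\end{proof}

\subsection{The number of zero exponents of a cover}\label{ss:main}

Our main result follows at once from Theorem~\ref{th:hodge} and Lemma~\ref{lm:zero}, both applied with $t=1$.

\begin{theorem}\label{th:main}
Let $S_0$ be a flat surface, with $\Sigma$ and $P$ as in Section~\ref{ss:covers}. For every $\varepsilon>0$ there exists $R$ such that every cover $S$ of $S_0$, of any degree $n$, satisfies
$$
z(S)\le\varepsilon n\qquad\text{or}\qquad n_R(S)>n/R .
$$
In particular, a square-tiled translation surface with $n$ squares and more than $\varepsilon n$ zero exponents has more than $n/R$ squares lying on essential closed chains of at most $R$ squares, where $R$ depends only on $\varepsilon$.
\end{theorem}

\begin{corollary}\label{cor:regular}
For every $\varepsilon>0$ there exists $R$ with the following property. If a regular square-tiled surface of genus $g\ge2$ has no essential closed chain of at most $R$ squares, then at least $(1-\varepsilon)g$ of its exponents are positive.
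\end{corollary}

\begin{proof}
All points over the origin of the torus have the same ramification index $e\ge2$. Hence $2g-2=n(1-1/e)\ge n/2$. Apply Theorem~\ref{th:main} with $\varepsilon/4$.
\end{proof}

We call a sequence of covers a \emph{residual tower} if it corresponds to a decreasing sequence of normal subgroups of finite index with trivial intersection, either in $\pi_1(X_0^*)$ or, when $X_0$ has genus at least two, in $\pi_1(X_0)$.

\begin{corollary}\label{cor:tower}
Along every residual tower of covers $S_j$ of every flat surface, the genera $g_j$ satisfy $z(S_j)/g_j\to0$.
\end{corollary}

\begin{proof}
For each $R$ we have $n_R(S_j)=0$ when $j$ is large, so $z(S_j)=o(n_j)$. By the Riemann--Hurwitz formula, $(2g_j-2)/n_j$ converges to $-\chi(X_0^*)>0$ in the first case and equals $-\chi(X_0)>0$ in the second.
\end{proof}

\begin{remark}
Corollary~\ref{cor:tower} is optimal, in the sense that $o(g)$ cannot be replaced by any specific smaller function; see Appendix~\ref{a:rate}.
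\end{remark}

\begin{remark}
The absence of poles on $S$ is necessary. Let $S_0$ be the square pillow, and take a residual tower of the sphere punctured at only three of its four corners. These surfaces have no short essential loops. But they are branched over three points, so their complex structures are constant along the orbit, and $z=g$.
\end{remark}

Any two points of Teichm\"uller space lie on a Teichm\"uller geodesic. For this reason Theorem~\ref{th:hodge} also applies to families of curves which have nothing to do with $\mathrm{SL}(2,\mathbb R)$. For a family $f$ of curves, let $u(f)$ be the rank of the largest subbundle of $H^{1,0}$ which is flat for the Gauss--Manin connection. It is an upper bound for the dimension of the fixed part of the Jacobians.

\begin{corollary}
Let $f$ be a non-isotrivial smooth family of compact curves of genus at least two over a connected algebraic curve, and let $X_0$ be a fiber. Let $f_j$ be families of connected unramified covers of the fibers of $f$, each defined after a finite base change. Suppose that their fibers $X_j$ over $X_0$ form a residual tower. Then $u(f_j)/g(X_j)\to0$.
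\end{corollary}

\begin{proof}
Choose a path in the base from $X_0$ to a nonisomorphic fiber $X_0'$. By Teichm\"uller's theorem, the marked surface $X_0'$ is $(X_0,J')$ for some holomorphic $q_0$ and some $t>0$. Lift the path to the base of $f_j$. The lift leads from $X_j$ to $(X_j,J')$, so the fiber of the flat subbundle is contained in $F\cap F'$. Now apply Theorem~\ref{th:hodge}.
\end{proof}

\begin{problem}
Along a residual tower, is there for every $\varepsilon>0$ a number $\delta>0$ such that eventually all but $\varepsilon g$ of the exponents exceed $\delta$?
\end{problem}

\begin{problem}
Which infinite groups arise as limits of the deck groups of regular square-tiled surfaces whose proportion of zero exponents stays bounded away from zero? Must such a group have a nontrivial finite conjugacy class?
\end{problem}

\appendix

\section{Cyclic covers and the rate of convergence}\label{a:rate}

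\begin{proposition}
Let $\varphi(n)=o(n)$. There is a residual tower of covers $S_j$ of the square pillow, of degrees $n_j$, such that $z(S_j)\ge\varphi(n_j)$ for all $j\ge1$.
\end{proposition}

\begin{proof}
For $N\ge4$ consider the cyclic cover $M_N=M_N(1,1,1,N-3)$ of \cite{FMZ}, given by
$$
w^N=(z-z_1)(z-z_2)(z-z_3)(z-z_4)^{N-3}.
$$
Every point over a corner is ramified, so the induced differential has no poles.

Let $0<k<N/3$. The $k$th eigenspace of the deck group in $H^1(M_N,\mathbb C)$ has dimension two. By the Chevalley--Weil formula (see \cite{EKZcyclic}), one of its two Hodge numbers is
$$
3\cdot\frac kN+\Big(1-\frac{3k}N\Big)-1=0 .
$$
So the flat Hermitian intersection form is definite on this eigenspace and on its conjugate, and all their exponents vanish. Each such $k$ contributes two to $z(M_N)$. Hence
$$
z(M_N)\ge 2N/3-2 ,
$$
while the genus of $M_N$ is at most $N-1$.

Let $C_N\subset\Pi$ be the normal subgroup of index $N$ defining $M_N$. Enumerate the nontrivial elements of the free group $\Pi$, and put $\Pi_0=\Pi$. Given $\Pi_{j-1}$, choose a subgroup $\Lambda\subset\Pi_{j-1}$, normal and of finite index $d$ in $\Pi$, which omits the first $j$ nontrivial elements. Put $\Pi_j=\Lambda\cap C_N$.

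The corresponding surface $S_j$ has degree $n_j$ with $N\le n_j\le dN$. It covers $M_N$, so its spectrum contains that of $M_N$. For $N$ large enough,
$$
z(S_j)\ge\frac{2N}3-2\ge\frac{n_j}{2d}\ge\varphi(n_j).
$$
The groups $\Pi_j$ decrease and have trivial intersection.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} D.~Aldous and R.~Lyons, \emph{Processes on unimodular random networks}, Electron. J. Probab. \textbf{12} (2007), 1454--1508.

\bibitem{Alexander} H.~Alexander, \emph{Holomorphic chains and the support hypothesis conjecture}, J. Amer. Math. Soc. \textbf{10} (1997), 123--138.

\bibitem{Andre} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992), 1--24.

\bibitem{Aulicino} D.~Aulicino, \emph{Affine invariant submanifolds with completely degenerate Kontsevich--Zorich spectrum}, Ergodic Theory Dynam. Systems \textbf{38} (2018), 10--33.

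\bibitem{AN} D.~Aulicino and C.~Norton, \emph{Shimura--Teichm\"uller curves in genus 5}, J. Mod. Dyn. \textbf{16} (2020), 255--288.

\bibitem{BR} E.~F.~Beckenbach and T.~Rad\'o, \emph{Subharmonic functions and surfaces of negative curvature}, Trans. Amer. Math. Soc. \textbf{35} (1933), 662--674.

\bibitem{BS} I.~Benjamini and O.~Schramm, \emph{Recurrence of distributional limits of finite planar graphs}, Electron. J. Probab. \textbf{6} (2001), no.~23.

\bibitem{EKZcyclic} A.~Eskin, M.~Kontsevich and A.~Zorich, \emph{Lyapunov spectrum of square-tiled cyclic covers}, J. Mod. Dyn. \textbf{5} (2011), 319--353.

\bibitem{EKZ} A.~Eskin, M.~Kontsevich and A.~Zorich, \emph{Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow}, Publ. Math. IH\'ES \textbf{120} (2014), 207--333.

\bibitem{EM} A.~Eskin and M.~Mirzakhani, \emph{Invariant and stationary measures for the $\mathrm{SL}(2,\mathbb R)$ action on moduli space}, Publ. Math. IH\'ES \textbf{127} (2018), 95--324.

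\bibitem{EMM} A.~Eskin, M.~Mirzakhani and A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\mathbb R)$ action on moduli space}, Ann. of Math. \textbf{182} (2015), 673--721.

\bibitem{FilipAlg} S.~Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. \textbf{183} (2016), 681--713.

\bibitem{FilipZero} S.~Filip, \emph{Zero Lyapunov exponents and monodromy of the Kontsevich--Zorich cocycle}, Duke Math. J. \textbf{166} (2017), 657--706.

\bibitem{Forni} G.~Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. \textbf{155} (2002), 1--103.

\bibitem{FMZ} G.~Forni, C.~Matheus and A.~Zorich, \emph{Square-tiled cyclic covers}, J. Mod. Dyn. \textbf{5} (2011), 285--318.

\bibitem{FMZzero} G.~Forni, C.~Matheus and A.~Zorich, \emph{Zero Lyapunov exponents of the Hodge bundle}, Comment. Math. Helv. \textbf{89} (2014), 489--535.

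\bibitem{Garnett} L.~Garnett, \emph{Foliations, the ergodic theorem and Brownian motion}, J. Funct. Anal. \textbf{51} (1983), 285--311.

\bibitem{Heins} M.~Heins, \emph{On the Lindel\"of principle}, Ann. of Math. \textbf{61} (1955), 440--473.

\bibitem{Lueck} W.~L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. \textbf{4} (1994), 455--481.

\bibitem{McMullen} C.~McMullen, \emph{Entropy on Riemann surfaces and the Jacobians of finite covers}, Comment. Math. Helv. \textbf{88} (2013), 953--964.

\bibitem{Moeller} M.~M\"oller, \emph{Shimura and Teichm\"uller curves}, J. Mod. Dyn. \textbf{5} (2011), 1--32.

\bibitem{Moonen} B.~Moonen, \emph{Linearity properties of Shimura varieties, I}, J. Algebraic Geom. \textbf{7} (1998), 539--567.

\bibitem{PW} A.~Putman and B.~Wieland, \emph{Abelian quotients of subgroups of the mapping class group and higher Prym representations}, J. Lond. Math. Soc. \textbf{88} (2013), 79--96.

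\bibitem{Strebel} K.~Strebel, \emph{Quadratic Differentials}, Springer, Berlin, 1984.

\bibitem{Wermer} J.~Wermer, \emph{The hull of a curve in $\mathbb C^n$}, Ann. of Math. \textbf{68} (1958), 550--561.

\bibitem{Xiao} G.~Xiao, \emph{Fibered algebraic surfaces with low slope}, Math. Ann. \textbf{276} (1987), 449--466.

\end{thebibliography}

\end{document}
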